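# A Sharp Condition for the Nonexistence of Wandering Domains of Infinitely Renormalizable Hénon-like Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a smooth infinitely renormalizable Hénon-like map with a priori bounds, Jacobian at most $b<1$, relative periods $r_n$ and total periods $R_n$. We prove that the deep renormalizations of $F$ have no wandering domains if $r_n+r_{n+1}\le aR_n\log(1/b)$, where $a>0$ depends only on the bounds. This covers all bounded combinatorics and many unbounded ones, and requires neither analyticity nor a small Jacobian. The condition is optimal up to the value of $a$: with a larger constant, there is a map with a wandering domain that enters every renormalization domain.

## 1 Introduction

This article determines for which combinatorics infinite renormalizability rules out wandering domains. A Hénon-like map has the form
$$F(x,y)=(h(x,y),x),$$
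where the *profile* $h(\cdot,0)$ is unimodal. A *wandering domain* is a nonempty connected open set whose forward orbit is defined and contains no point attracted to a periodic orbit.

In dimension one, a smooth map with nonflat critical points has no wandering interval, whatever its combinatorics [MS]. On surfaces, homoclinic tangencies can create wandering domains. Examples were built by Colli and Vargas [CV], Kiriki and Soma [KS], and Berger and Biebler [BB].

Van Strien [vS] and Lyubich and Martens [LM] asked what happens for infinitely renormalizable Hénon maps. Ou [O1] proved that there are no wandering domains for analytic, strongly dissipative maps of period-doubling type. His thesis [O2] extends this to stationary combinatorics, and is the strongest earlier result known to us. Renormalization theory has since moved beyond the perturbative setting of [CLM, H], to smooth maps of bounded type whose Jacobian need not be small [CLPY1, CLPY2, Y].

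One might expect that a priori bounds always exclude wandering domains, as they do on the interval. This is false, and we locate the threshold. Let $F_n$ be the renormalizations of $F=F_0$, let $r_n$ be the period of $F_{n+1}$ relative to $F_n$, and let $R_n=r_0\cdots r_{n-1}$. Definitions are in Section 3.

**Theorem A.** *Given $K$, there exists $a>0$ with the following property. Let $F$ be a $C^\infty$ Hénon-like map with $0<|\operatorname{Jac}F|\le b<1$ that is infinitely renormalizable with a priori bounds $K$. Consider the condition*
$$r_n+r_{n+1}\le a\,R_n\log(1/b).\tag{G$_n$}$$

1. *If $(\mathrm G_n)$ holds for all large $n$, then $F_n$ has no wandering domain for all large $n$.*
2. *If $(\mathrm G_n)$ holds for all $n\ge0$, then $F$ has no wandering domain.*

Part 1 says that the stable manifolds of periodic points are dense in the trapped part of every deep renormalization domain. It applies for every $b<1$ to bounded combinatorics, and more generally whenever $R_{n+1}\le R_n^q$ for large $n$, with $q<(1+\sqrt5)/2$.

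**Theorem B.** *There exist $K$ and $C$ such that, for arbitrarily small $b$, there is a $C^\infty$ Hénon-like map $F$ with $0<|\operatorname{Jac}F|\le b$ and the following properties. It is infinitely renormalizable with a priori bounds $K$, it satisfies*
$$r_n+r_{n+1}\le C\,R_n\log(1/b)\quad\text{for all }n,$$
*and every $F_n$ has a wandering domain. One wandering domain of $F$ enters every renormalization domain.*

The a priori bounds are a hypothesis. For bounded type they follow from convergence of renormalization (Remark 3.4), but we do not derive them for general unbounded combinatorics. We also do not know whether the map in Theorem B can be chosen analytic.

The proof of Theorem A starts from two ideas of Ou: horizontal size expands, and *thickness* gives a lower bound where expansion fails. His proof also uses that the depths of successive failures grow like a tower of exponentials. This is no longer true for unbounded combinatorics, and we replace it by a *counting argument*. Polynomial interpolation turns finitely many smooth orbits into solutions of a holomorphic system, and the degree of that system limits how much several consecutive folds can contract. The degree count is in the spirit of the crossed mappings of [HO].

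Theorem B places a finite chain of folds, of the kind used in [CV, KS, BB], at every second renormalization level. The tangencies are obtained from a measure estimate instead of Newhouse thickness.

### Outline of the article

Sections 2 and 3 contain the preliminaries, and Section 4 describes one renormalization level. Section 5 shows that wandering sets at deep levels are horizontally very short. Section 6 shows that they cannot remain so short, which proves Theorem A. Section 7 proves Theorem B.

## 2 Notations

Let $I=[-2,2]$ and $Q=I\times I$, with projections $\pi_x,\pi_y$. An orbit of $F$ is written as a sequence with $x_{i+1}=h(x_i,x_{i-1})$. A *$\delta$-pseudo-orbit* of $f$ satisfies $|x_{i+1}-f(x_i)|\le\delta$. To *trim* an interval by $\theta$ is to remove a piece of length $\theta$ at each end. The constants $C$, $\gamma>0$ and $O(1)$ depend only on $K$, unless a subscript indicates more.

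The Poincaré density of $J=(u,v)$ is $\rho_J(x)=1/(x-u)+1/(v-x)$. We use three standard facts about it; see [MS] for background.

**(P1)** If $L\subset J$ has Poincaré diameter at most $B$ in $J$, then $\rho_L\ge(1+\gamma_B)\rho_J$ on $L$.

**(P2)** A diffeomorphism $f$ of $J$ with Schwarzian derivative $Sf\le0$ does not decrease Poincaré lengths. If also $Sf\le-q$ on $(x-d,x+d)\subset J$ and $qd^2\le1$, then
$$|f'(x)|\,\rho_{f(J)}(f(x))\ge\rho_J(x)+qd/4.$$
Indeed, the excess over $\rho_J(x)$ is $\int_{J-x}(t^{-2}-\varphi(t)^{-2})\,dt$, where $\varphi''=-\frac12Sf(x+t)\varphi$, $\varphi(0)=0$ and $\varphi'(0)=1$.

**(P3)** Fix $H>0$, and let $\ell$ be the Poincaré length of a subinterval $J$. Trim $J$ by $\varepsilon|J|$ and move the ends of the ambient interval by at most $\varepsilon|J|/2$. Then $\min(\ell,H)$ is multiplied by at least $1-C_H\varepsilon$. Indeed, if the new length is less than $H$, the trimmed interval is at distance at least $|J|/C_H$ from the boundary.

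We also use the interpolation inequality $\|u\|_{C^j}\le C_k\|u\|_{C^0}^{1-j/k}\|u\|_{C^k}^{j/k}$, and *Kergin interpolation* [Ke, Mi]. The latter says that, given a $C^d$ function $u$ on a convex subset of $Q$ and any $d+1$ points of that set, there is a polynomial of degree at most $d$ that agrees with $u$ at these points and has coefficients bounded by $C_d\|u\|_{C^d}$.

## 3 Hénon-like Maps

### 3.1 Renormalization and a priori bounds

**Definition 3.1.** For $K\ge2$, the class $\mathcal U(K)$ consists of the maps $f:I\to\mathbb R$ with $\|f\|_{C^3}\le K$ and the following properties.

1. There is a point $c$ with $(x-c)f'(x)\le-(x-c)^2/K$ for all $x$, and $Sf\le-1/K$ away from $c$.
2. There are $\beta<c<\beta'$ with $f(\beta)=f(\beta')=\beta$, and $f'\ge1+1/K$ on $[-2,\beta]$.
3. $f(c)\ge c+1/K$, and $\beta,\beta',f(c)$ lie in $I$ at distance at least $1/K$ from $\partial I$.

These conditions imply $Sf(x)\le-\gamma/(x-c)^2$. Hénon-like maps are taken to be $C^\infty$ on $Q$ with $\partial_yh\neq0$, so they are diffeomorphisms onto their images.

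**Definition 3.2.** Let $F$ and $F'=(h',x)$ be Hénon-like, and let $I'$ be the convex hull of $I\cup h'(Q)$. We call $F'$ a *renormalization* of $F$ with period $r\ge2$ if there are an affine map $s$ and an embedding $\psi:I'\times I\to Q$ such that $F^r$ is defined on the image of $\psi$,
$$\psi^{-1}=(s^{-1}\pi_yF^r,\ s^{-1}\pi_y),\qquad\text{and}\qquad F^r\psi=\psi F'\ \text{ on }Q.\tag{3.1}$$

This is the change of coordinates of [CLM, H]. A renormalization of a renormalization is again a renormalization, with the composed chart.

**Definition 3.3.** The map $F=F_0$ is *infinitely renormalizable with a priori bounds $K$* if there are maps $F_n=(h_n,x)$, each $F_{n+1}$ being a renormalization of $F_n$ with data $r_n,s_n,\psi_n$, such that
$$f_n:=h_n(\cdot,0)\in\mathcal U(K),\qquad\|h_n\|_{C^3}\le K,\qquad\|D\psi_n^{\pm1}\|\le K^{r_n}.$$

In particular $K^{-r_n}\le|s_n'|\le1$. The definition is preserved on passing to a subsequence of levels.

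A set is *wandering* for $F_n$ if its forward orbit stays in $Q$ and none of its points converges to a periodic orbit. The chart $\psi_n$ takes wandering sets of $F_{n+1}$ to wandering sets of $F_n$.

**Remark 3.4.** Suppose that the renormalizations of a map have bounded type and approach the unimodal renormalization horseshoe, in $C^3$ on a fixed neighborhood of the dynamical interval. The horseshoe is a compact family of analytic maps with negative Schwarzian derivative, whose return maps extend beyond their restrictive intervals. These maps satisfy the bounds above with a uniform $K$. The bounds are open conditions on boundedly many iterates, so Definition 3.3 holds from a deep level on. For convergence theorems see [CLM, H] in the perturbative case, and [CLPY1, CLPY2, Y] without smallness of the Jacobian. Unbounded examples are given in Remark 7.2.

### 3.2 Thin levels

From here to the end of Section 6, $F$ is as in Theorem A. Put $\Sigma_n=r_0+\dots+r_{n-1}$.

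**Lemma 3.5.** *For all $n$ and $k$,*
$$e^{-C_FR_n}\le|\partial_yh_n|\le b^{R_n}K^{4\Sigma_n},\qquad\|h_n\|_{C^k}\le C_{F,k}K^{C_k\Sigma_n}.$$

*Proof.* The chart $\psi_0\cdots\psi_{n-1}$ conjugates $F_n$ to $F^{R_n}$, and the modulus of its Jacobian lies between $K^{-2\Sigma_n}$ and $K^{2\Sigma_n}$. This gives the first estimate.

Differentiate (3.1) $k$ times. Derivatives of order $k$ occur linearly, with coefficients made of first derivatives. Hence
$$\|h_{n+1}\|_{C^k}\le K^{C_kr_n}\big(\|h_n\|_{C^k}+(1+\|h_n\|_{C^{k-1}})^{C_k}\big).$$
The second estimate follows by induction on $k$. ∎

Define
$$\delta_n=b^{R_n/10},\qquad\Lambda_n=K^{\Sigma_{n+2}}.$$
Note that $\delta_{n+1}\le\delta_n^2$. Level $n$ is *thin* if $\Lambda_n^A\le1/\delta_n$. Here $A=A(K)$ is chosen last, so large that every factor $\Lambda_n^{O(1)}$ below is negligible compared with the fixed powers of $\delta_n$ that occur.

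Summing $(\mathrm G_i)$ over $i\le n$ gives $\Sigma_{n+2}\le2aR_n\log(1/b)$. Thus, for small $a$, all levels are thin in part 2 of Theorem A. In part 1 the sum acquires an additive constant, and all large levels are thin.

**Lemma 3.6.** *Assume $(\mathrm G_n)$ for large $n$. After passing to a subsequence of levels and doubling $a$, we may also assume $R_{n+3}\ge R_n^{4/3}$.*

*Proof.* Put $n_0=0$. Let $n_{i+1}$ be the largest $n>n_i$ with $R_n\le R_{n_i}^{4/3}$ and $r_n\le R_{n_i}^{1/2}$, or $n_i+1$ if there is none. The index $n_{i+1}+1$ violates one of these inequalities. Therefore
$$R_{n_{i+3}}\ge R_{n_{i+1}+2}\ge R_{n_i}^{4/3}.$$
The new periods satisfy $r_i'\le\max(R_{n_i}^{1/3},r_{n_i})$, so $R_{n_{i+1}}\le C_FR_{n_i}^2$. They also satisfy $r'_{i+1}\le\max(R_{n_{i+1}}^{1/3},R_{n_i}^{1/2},r_{n_i+1})$. Hence $r_i'+r'_{i+1}\le r_{n_i}+r_{n_i+1}+o(R_{n_i})$. ∎

## 4 Structure and Dynamics of One Renormalization Level

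In this section, levels $n$ and $n+1$ are thin. We drop the index $n$ and write $g=f_{n+1}$, with special points $c_g,\beta_g,\beta_g'$. We extend $f$ slightly beyond $I$, keeping its bounds up to a constant.

Lemma 3.5 and interpolation give
$$|h-f|\le2\delta^9,\qquad\|h-f\|_{C^1}\le\delta.$$
An orbit that stays in $Q$ therefore lies in $[\beta-\delta^{1/2},\beta'+\delta^{1/2}]$, since other points are pushed out through the left end of $I$.

### 4.1 The restrictive interval

**Lemma 4.1.** *Let $\tilde g=s^{-1}f^rs$.*

1. *$\|\tilde g-g\|_{C^2(I)}\le\delta$.*
2. *$|Df^{r-1}|\ge\Lambda^{-O(1)}$ on $f(sI)$. The interval $f^i(sI)$ contains $c$ for $i=0$, and does not for $0<i<r$.*
3. *$\beta'-f(c)\ge\Lambda^{-O(1)}$ and $\beta'_g-g(c_g)\ge\Lambda^{-O(1)}$.*

*Proof.* The orbit of $(x_1,x_0)=\psi(X,0)$ has $x_r=s(X)$ and $x_{2r}=s(g(X))$. Hence $|\tilde g-g|\le\delta^8$. Both maps have $C^3$ norm at most $\Lambda^{O(1)}$, and interpolation gives (1).

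By (3.1), $|\partial_x\pi_yF^r|\ge K^{-2r}$ at $(x_{r+1},x_r)$. This derivative differs from $Df^{r-1}(f(sX))$ by at most $\delta\Lambda^{O(1)}$. Since $\tilde g$ has a critical point, (2) follows.

Suppose $f(c)>\beta'-K^{-Cr}$, with $C$ large. Then $f^r(c)$ lies to the left of the preimage of $c$ in $(\beta,c)$. By (1), $sI$ contains $f^r(c)$, so it contains this preimage, contrary to (2). Thus $\beta'-f(c)\ge K^{-Cr}$. The same argument at level $n+1$ applies to $g$. ∎

It follows that $\tilde g$ is unimodal, with a repelling fixed point $\tilde\beta$ and a symmetric point $\tilde\beta'$ within $C\delta$ of $\beta_g$ and $\beta_g'$. Put
$$T=s[\tilde\beta,\tilde\beta']\subset[\beta,\beta'],\qquad p=s\tilde\beta.$$
Then $f^r(\partial T)=\{p\}$ and $f^r(\operatorname{int}T)\subset\operatorname{int}T$. The orbit of $p$ avoids $\operatorname{int}T$: by the minimum principle for negative Schwarzian derivative, $\tilde g$ has no fixed point in $(\tilde\beta,\tilde\beta')$ with multiplier greater than $1$.

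Let $I_g(t)$ be the interval between $\beta_g+t$ and its symmetric point. By Lemma 4.1(3), there is $\mu=\Lambda^{-O(1)}$ such that, for $t\le\mu$, $g$ maps $I_g(t)$ into itself at distance at least $t/C$ from the ends. In particular,
$$I_g(t)\times I\ \text{ is forward invariant under }F_{n+1}\quad\text{for }\delta^{1/2}\le t\le\mu.\tag{4.1}$$
Define $I_{\tilde g}(t)$ in the same way, and put $T_j=sI_{\tilde g}(j\mu/3)$. Thus $T\supset T_1\supset T_2\supset T_3$. These intervals are $f^r$-invariant, and their boundaries are at least $\Lambda^{-O(1)}$ apart.

**Lemma 4.2.** *There is $\varepsilon_0=\varepsilon_0(K)>0$ such that, if $\operatorname{dist}(y,T)\le\varepsilon_0|T|$ and $\operatorname{dist}(x,f(T))\le\delta^{1/2}$, then $(x,y)\in\psi(Q)$ and*
$$\psi^{-1}(x,y)=\big(s^{-1}f^{r-1}(x)+O(\delta\Lambda^{O(1)}),\ s^{-1}y\big).$$

*Proof.* Let $Y=s^{-1}y$, and let $V$ be the $\delta^{1/2}$-neighborhood of the $f$-image of the convex hull of $T\cup\{y\}$. The horizontal segment $\psi(I\times\{Y\})$ meets $V\times\{y\}$ at $F^r\psi(Y,0)$. The function $\pi_yF^r$ sends the endpoints of this segment to $\partial(sI)$. On $V\times\{y\}$ this function is $\delta\Lambda^{O(1)}$-close to $f^{r-1}$, and so stays away from $\partial(sI)$. Hence the segment contains $V\times\{y\}$. The formula follows from (3.1). ∎

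### 4.2 Expansion outside the restrictive interval

We need an expansion rate that is polynomial in $1/\log\Lambda$, uniformly in the combinatorics.

**Proposition 4.3.** *Let $x_0,\dots,x_t$ be a $\delta$-pseudo-orbit of $f$ in $[\beta-\delta^{1/2},\beta'+\delta^{1/2}]$, with $x_i\notin T_2$ for $i<t$. Then*
$$\prod_{i<t}|f'(x_i)|\ge\Lambda^{-O(1)}e^{\chi t},\qquad\chi=\gamma(\log\Lambda)^{-6}.$$

*Proof.* Let $\hat I\subset I$ be a definite open neighborhood of $[\beta,\beta']$ whose endpoints have the same image. The set
$$P=(\mathbb R\setminus\hat I)\cup\bigcup_{i<r}f^i(T_3)$$
is forward invariant and contains $c$. Let $\rho$ be the Poincaré density of its gaps, and put $d_i=\operatorname{dist}(x_i,P)$. Then $1/d_i\le\rho(x_i)\le2/d_i$. Fix a large $C_1$, and let $u$ be the first index with $d_u<\Lambda^{-C_1}$, or $u=t$ if there is none.

*One step.* Let $i+1<u$. The gap of $f^{-1}(P)$ containing $x_i$ is mapped diffeomorphically onto a gap of $P$. If it contains the $d_i/4$-neighborhood of $x_i$, apply the quantitative form of (P2). Otherwise its density at $x_i$ is at least $2\rho(x_i)$. In both cases,
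$$\Gamma_i:=\frac{|f'(x_i)|\rho(x_{i+1})}{\rho(x_i)}\ge(1-\delta\Lambda^{O(1)})\Big(1+\frac{\gamma d_i^2}{(x_i-c)^2}\Big).\tag{4.2}$$

*One block.* Let $t_0=\lceil C_2r\log\Lambda\rceil\le C\log^2\Lambda$, with $C_2$ large. We claim that any $t_0$ consecutive factors $\Gamma_i$ have product at least $1+\kappa^2/t_0^2$, for a small constant $\kappa$.

Suppose not, and number the block from $0$. By (4.2), $d_i\le C\kappa|x_i-c|/t_0$ throughout the block. The point $q_0\in P$ nearest to $x_0$ then belongs to the cycle of $T_3$. Put $q_i=f^i(q_0)$. By induction on $i$,
$$|x_i-q_i|\le2d_0\prod_{j<i}|f'(x_j)|\le8d_i.$$
The first inequality holds because each step has relative distortion at most $C|x_j-q_j|/|x_j-c|+\delta\Lambda^{O(1)}\le C\kappa/t_0$. The second holds because the partial products of the $\Gamma_j$ are at most $2$.

Once in every $r$ steps we have $q_i\in T_3$, while $x_i\notin T_2$. At these times $|x_i-q_i|\le C\kappa|T|$, so both points are near $\partial T$. From the second such time on they are near $p$, where $Df^r\ge1+1/(2K)$. Their distance, initially at least $\Lambda^{-C_1}$, then grows by a definite factor every $r$ steps. This is impossible if $C_2$ is large, and the claim follows.

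Multiplying over blocks proves the estimate up to time $u-1$. The next factor is at least $\Lambda^{-O(1)}$.

*The remaining steps.* If $u<t$, then $x_u$ is $\Lambda^{-C_1}$-close to $f^j(y)$ for some $y\in T_3$ and $0<j<r$. The pseudo-orbit enters $T_2$ within $r-j$ steps, so $t-u\le r-j$. By Lemma 4.1(2) and $|f'|\le K$, every subproduct of $|Df^{r-1}(f(y))|$ is at least $\Lambda^{-O(1)}$. For large $C_1$, the same bound holds for the remaining factors. ∎

**Corollary 4.4.**

1. *If an orbit of $F$ stays in $Q$ and $x_0,\dots,x_{t-1}\notin T_2$, then $|\partial x_t/\partial x_0|\ge\Lambda^{-O(1)}e^{\chi t/2}$.*
2. *Let $y_1,\dots,y_t$ be an $f$-orbit in $[\beta,\beta']$ with $y_i\notin T_2$ for $i<t$, where $t\le\infty$. For each $x_0\in I$ there is an $F$-orbit with $|x_i-y_i|\le\delta\Lambda^{O(1)}$, and with $x_t=y_t$ if $t<\infty$. The points $(x_1,x_0)$ form a continuous graph over $x_0\in I$, called the* leaf *of $(y_i)$. If $t=\infty$ and $(y_i)$ is eventually periodic, every point of the leaf converges to a periodic orbit.*

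*Proof.* (1) The derivatives $\xi_i=\partial x_i/\partial x_0$ satisfy $\xi_{-1}=0$ and
$$\xi_{i+1}=f'(x_i)\xi_i+O(\delta)(|\xi_i|+|\xi_{i-1}|).$$
Since $|f'(x_i)|\ge\Lambda^{-O(1)}$, induction gives $|\xi_{i+1}|\ge(1-\delta\Lambda^{O(1)})|f'(x_i)\xi_i|$. Apply Proposition 4.3.

(2) For $\xi_i=x_i-y_i$, the orbit equation reads $\xi_{i+1}-f'(y_i)\xi_i=N_i(\xi)$. Here $N=O(\delta+\|\xi\|_\infty^2)$ has Lipschitz constant $O(\delta+\|\xi\|_\infty)$. Solving backward, Proposition 4.3 shows that the left side has an inverse of norm $\Lambda^{O(1)}$ on $\ell^\infty$. The contraction principle gives the solution and its continuity in $x_0$.

For a periodic sequence $(y_i)$, the same argument gives a periodic solution. The difference $\zeta$ of two solutions satisfies $\limsup|\zeta_i|\le\frac12\limsup|\zeta_i|$, and so tends to zero. ∎

## 5 The Expansion Argument

The goal of this section is the following bound.

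**Proposition 5.1.** *Assume that all large levels are thin. For all large $n$, every wandering path $W$ of $F_n$ satisfies $|\pi_xW|\le10\,\delta_n^{1/10}$.*

We first bound the first entry domains. Since the orbit of $\partial T$ avoids $\operatorname{int}T$, a component $L$ of the set of points that first enter $\operatorname{int}T$ at time $t\ge0$ is mapped by $f^t$ diffeomorphically onto $\operatorname{int}T$.

**Lemma 5.2.** *Every such $L$ has Poincaré diameter at most $B=B(K)$ in $(\beta,\beta')$.*

*Proof.* The successive preimages of $c$ under the increasing branch converge to $\beta$, and their symmetric points converge to $\beta'$. Together with $c$, they form a two-sided sequence whose consecutive terms are at bounded Poincaré distance.

If $L$ contained two consecutive terms, then $f^k(L)$ and $f^{k+1}(L)$ would both contain $c$, for some $k$. Necessarily $k\ge t$, so two consecutive iterates of $T$ would contain $c$. This contradicts Lemma 4.1(2) and $f^r(T)\subset T$. ∎

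*Proof of Proposition 5.1.* An *approach* at level $n$ consists of a closed interval $J\subset(\beta,\beta')$, a wandering path $W$, and a number $\varepsilon$, such that
$$|J|\ge\delta^{1/10},\qquad\operatorname{dist}(J,c)\ge\delta^{1/5},\qquad\pi_xW=f(J),$$
and $\pi_yW$ lies within $\varepsilon|J|$ of $J$.

A wandering path that violates the proposition gives an approach with $\varepsilon\le\delta^{1/8}$. Indeed, take a subpath over an interval of length $3\delta^{1/10}$ away from $c$, apply $F$, trim the interval by $\delta^{1/4}$, and pass to a subpath again. We show that an approach with small $\varepsilon$ produces one at the next level.

*Passing to the next level.* Let $J^\circ$ be $J$ trimmed by $\delta^{1/4}$. Then $f(J^\circ)$ lies in $f(J)$ at distance at least $\gamma\delta^{9/20}$ from the ends. Hence $W$ meets every leaf whose initial point $y_1$ is in $f(J^\circ)$.

By Corollary 4.4(2), $J^\circ$ contains no preimage of $p$. By Proposition 4.3, some iterate of $J^\circ$ meets $\operatorname{int}T$. So $J^\circ$ lies in one first entry domain $L$, with entry time $t$. Put $J'=s^{-1}f^t(J^\circ)$. Proposition 4.3 gives $|J'|\ge\Lambda^{-O(1)}\delta^{1/10}$.

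If $t\ge1$, apply Corollary 4.4(2) to the endpoints of $J^\circ$. It shows that $F^{t-1}(W)$ has a subpath with $x$-projection $f^t(J^\circ)$. By Lemma 4.2, the image of this subpath under $\psi^{-1}F$ has $y$-projection $J'$ and satisfies $x=g(y)+O(\delta\Lambda^{O(1)})$.

If $J'$ meets the $\delta^{1/4}$-neighborhood of $c_g$, remove that neighborhood, keep the piece of larger Poincaré length, and take a subpath over it. We call this a *cut*. A cut retains at least a third of the Poincaré length and a definite fraction of the Euclidean length.

If $t=0$, take a subpath of $W$ with $x$-projection $f(J^\circ)$ and apply $\psi^{-1}$, which Lemma 4.2 allows. The $x$-projection of the result is $g(J')$, up to errors $\delta\Lambda^{O(1)}$ at the ends. No cut is needed, because $\operatorname{dist}(J',c_g)\ge\delta^{1/5}/2$.

In both cases, trim the interval by $\delta^{1/4}$ to obtain $J_{n+1}$, and take a subpath with $x$-projection $g(J_{n+1})$. This path is wandering for $F_{n+1}$, by (4.1). Moreover,
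$$|J_{n+1}|\ge\delta_n^{1/9}\ge\delta_{n+1}^{1/10},\qquad\operatorname{dist}(J_{n+1},c_g)\ge\delta_n^{1/4}\ge\delta_{n+1}^{1/5}.$$
The number $\varepsilon$ increases by at most $C\delta_n^{1/8}$. These increments are summable, so if the starting level is large, the construction continues forever with $\varepsilon<\varepsilon_0/2$.

*The contradiction.* Let $\ell_n$ be the Poincaré length of $J_n$, and use (P3) with $H=100B$. Lemma 5.2 gives $\ell_n\le2B$. If there is no cut at level $n$, then (P1) and (P2) give $\ell_{n+1}\ge(1+\gamma)\ell_n$. In all cases,
$$\ell_{n+1}\ge\tfrac14\min\big(H,\ \text{Poincaré length of }J_n^\circ\text{ in }L\big).\tag{5.1}$$
Since $\ell_n$ is bounded, there are infinitely many cuts.

After a cut at level $n$, the ratio $\operatorname{dist}(J_{n+1},c_{n+1})/|J_{n+1}|$ is at most $\delta_n^{1/8}$. It remains $O(\delta_n^{1/8})$ during the following steps with $t=0$. Those steps have no cuts, so they cannot continue forever.

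At the next step with $t\ge1$ we have $c\notin L$. An endpoint of $L$ is then at distance $O(\delta_n^{1/8})|J^\circ|$ from $J^\circ$. For large $n$, the Poincaré length of $J^\circ$ in $L$ therefore exceeds $H$. By (5.1) the next length is at least $25B$, a contradiction. ∎

## 6 The Thickness and the Counting Argument

In Sections 6.1 and 6.2 we assume $(\mathrm G_n)$ for large $n$ and use the subsequence from Lemma 3.6. We suppose that the renormalizations have wandering domains at arbitrarily deep levels, and derive a contradiction.

### 6.1 Thickness

Let $U_n$ be a wandering domain at a large level, with a base point. By Proposition 5.1, all its iterates have horizontal size at most $10\delta_n^{1/10}$.

Let $t_n$ be the first time at which the $x$-coordinate of the base point lies in $T_1$. Before this time all orbits from $U_n$ avoid $T_2$. Suppose $U_n$ contains the disk of radius $e^{-\tau_n}$ about the base point, with $\tau_n\ge0$. Corollary 4.4(1), applied along a horizontal radius, gives
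$$t_n\le C(\log\Lambda_n)^6(\tau_n+\log\Lambda_n).\tag{6.1}$$
By Lemma 4.2 and (4.1), the set $U_{n+1}=\psi_n^{-1}F_n^{t_n+1}(U_n)$ is a wandering domain of $F_{n+1}$. We transport the base point and repeat.

**Lemma 6.1.** *For all large $n$, one can take $\tau_n\le R_n^{100}$.*

*Proof.* By Lemma 3.5, $\|DF_n^{-1}\|\le e^{C_FR_n}$. So we may take $\tau_{n+1}=\tau_n+C_FR_n(t_n+1)+Cr_n$. Since $\log\Lambda_n\le C_FR_n$ and $R_{n+1}\le C_FR_n^2$, (6.1) yields
$$\tau_{n+1}+R_{n+1}\le R_n^8(\tau_n+R_n)$$
for large $n$. Finally, $R_{i+3}\ge R_i^{4/3}$ implies $\sum_{i<n}\log R_i\le12\log R_n$. ∎

### 6.2 Counting orbits through the folds

Put $k=60$ and $d=2^k$, and take $n$ large. Then $R_{n+k}\ge R_n^{300}$. Choose $d+1$ equally spaced points on a horizontal segment of length $e^{-\tau_n}/2$ in $U_n$, one of them being the base point.

For each of these points, list its first coordinates in
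$$U_m,\ F_m(U_m),\ \dots,\ F_m^{t_m}(U_m)\qquad(n\le m<n+k),$$
followed by its first coordinate in $U_{n+k}$. This gives a sequence $z_0,\dots,z_N$. Let $x_0,\dots,x_N$ be the sequence of the base point, and put $\zeta_j=z_j-x_j$.

Each step has the form $z_{j+1}=\varphi_j(z_j)+e_j(z_j,y_j)$. The second coordinate $y_j$ is an affine function of $z_{j-1}$, and is constant for $j=0$. There are two kinds of steps at level $m$.

- At a *regular* step, $\varphi_j=f_m$ and $e_j=h_m-f_m$.
- At the *fold*, which is the last step of the level, $\varphi_j=s_m^{-1}f_m^{r_m}$ and $e_j=\pi_x\psi_m^{-1}F_m-\varphi_j$.

In both cases $|e_j|\le\delta_m^8$. By Lemma 3.5 and interpolation, for large $n$,
$$\|e_j\|_{C^d}\le\delta_m,\qquad\|\varphi_j\|_{C^{d+1}}\le\Lambda_m^{O(1)}.$$

**A polynomial system.** Replace $\varphi_j$ by its Lagrange–Hermite interpolant at our $d+1$ points, and $e_j$ by its Kergin interpolant. Call the sum $p_j$. Our $d+1$ sequences solve $z_{j+1}=p_j(z_j,y_j)$ exactly.

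The nodes for $\varphi_j$ lie within $10\delta_m^{1/10}$ of $x_j$. By Newton's formula, for complex $(z_j,y_j)$ within distance $1$ of their base values,
$$p_j=x_{j+1}+A_j\zeta_j+B_j\zeta_j^2+O\big(\Lambda_m^{O(1)}(|\zeta_j|^3+\delta_m^{1/10})\big),\tag{6.2}$$
where $A_j=\varphi_j'(x_j)$ and $B_j=\varphi_j''(x_j)/2$. At a fold, $|A_j|+|B_j|\ge\gamma$ by Lemma 4.1(1).

For $n\le m\le n+k$, put
$$\theta_m=\delta_m^{\,2^{m-n-k}/100}.$$
Then $\theta_{m+1}\le\theta_m^4$ and $\delta_m^{1/10}\le\theta_m^{10}$. By the choice of $A$, the factors $\Lambda_m^{O(1)}$ are at most $\theta_m^{-1/10}$.

In the last equation, replace $z_N$ by the Lagrange polynomial $e(z_0)$ that takes the $d+1$ final values at the $d+1$ initial values. The final values lie within $10\delta_{n+k}^{1/10}$ of $x_N$. By Lemma 6.1, for $|\zeta_0|\le1$,
$$|e(z_0)-x_N|\le C_d\,e^{dR_n^{100}}\delta_{n+k}^{1/10}\le\theta_{n+k}.$$
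We now have $N$ polynomial equations in $z_0,\dots,z_{N-1}$, with at least $d+1$ distinct solutions.

**The degree of the system.** We choose radii $\rho_j$ and model polynomials $\Psi_j$, and put $\rho_N=\theta_{n+k}$.

At the fold of level $m$, let $\Psi_j=A_j\zeta_j+B_j\zeta_j^2$. Choose $\rho_j\in\{\theta_m,3\theta_m\}$ with $\big||A_j|-|B_j|\rho_j\big|\ge\gamma\theta_m$, which is possible because $|A_j|+|B_j|$ is bounded below. Then $|\Psi_j|\ge\gamma\theta_m^2$ on $|\zeta_j|=\rho_j$.

At the regular steps of level $m$, let $\Psi_j=A_j\zeta_j$, and define the radii backward from the fold by
$$|A_j|\rho_j=\rho_{j+1}+\theta_m.$$
Proposition 4.3 gives $\theta_m/K\le\rho_j\le\theta_m^{9/10}$. Hence the polydisk $\Delta=\{|\zeta_j|<\rho_j,\ 0\le j<N\}$ contains our $d+1$ solutions, and (6.2) holds on $\overline\Delta$.

On the face $|\zeta_j|=\rho_j$ of $\overline\Delta$ we claim that
$$|(p_j-z_{j+1})-\Psi_j|<|\Psi_j|.$$
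At a regular step, (6.2) bounds the left side by $\theta_m^{3/2}+\rho_{j+1}$, which is less than $|A_j|\rho_j$. At a fold, it bounds the left side by $\theta_m^{5/2}+\theta_{m+1}^{9/10}$, which is less than $\gamma\theta_m^2$.

The linear homotopy from our system to $(\Psi_j)$ therefore has no zero on $\partial\Delta$, and the two systems have the same degree. There are $k$ folds, so this degree is at most $2^k=d$. A holomorphic system without boundary zeros has finitely many zeros, each of positive multiplicity. So there are at most $d$ solutions in $\Delta$, a contradiction.

### 6.3 Nonexistence of wandering domains

*Proof of Theorem A.* If infinitely many $F_n$ had wandering domains, the charts would give wandering domains at every level. This contradicts Sections 6.1 and 6.2, and proves part 1.

In part 2 all levels are thin. Let $U$ be a wandering domain of $F_n$. Corollary 4.4(1), applied to a horizontal segment in $U$, shows that the $x$-coordinate of some point of $U$ enters $T_2$. A neighborhood of that point enters $T_1$. By Lemma 4.2 and (4.1), it gives a wandering domain of $F_{n+1}$. Thus a wandering domain of $F$ would give one at every level, contrary to part 1. ∎

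## 7 Wandering Domains at the Threshold

We construct analytic maps $G_0,G_1,\dots$, each a renormalization of a slight modification of the previous one. At even levels we add a finite chain of folds. The chain contracts an open set and delivers it to the beginning of the next chain. In this section constants are absolute, $M$ is large, and $o(1)$ refers to $M\to\infty$.

### 7.1 Orbits with a prescribed itinerary

Let $q(x)=1-2x^2$ and $\mathbb D=\{|z|<10\}$. A real-symmetric holomorphic map $G=(h,x)$ on $\mathbb D^2$ is *$M$-standard* if
$$e^{-5M/4}\le|\partial_yh|\le e^{-3M/4},\qquad|h-f|\le\delta:=e^{-M/2},$$
for some $f$ that is within a small fixed distance of $q$ on $\mathbb D$, with $f(\pm1)=-1$ and critical value $f(c)=1$. The map $G_0=(q(x)-e^{-M}y,\,x)$ is an example. Put
$$L=\lceil M^2\rceil,\qquad N=\lceil M^8\rceil,\qquad\eta=M^{-20}.$$

The ratios $(1-f(x)^2)/((x-c)^2(1-x^2))$ and $-f'(x)/(x-c)$ are close to $4$. So $f$ expands the metric $|dx|/\sqrt{1-x^2}$ by a factor between $1.9$ and $2.1$.

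An $f$-orbit $\alpha_1,\dots,\alpha_{l+1}$ in $(-1,1)$ is *admissible* if $l\le3L$ and $|\alpha_i-c|\ge\eta$ for $i\le l$. The first ratio shows that $1-\alpha_j^2\ge\min(1-\alpha_i^2,\eta^2)$ for $i\le j$. Hence
$$\eta\,1.9^{\,j-i}\le|Df^{j-i}(\alpha_i)|\le5^{j-i}.\tag{7.1}$$

The *word* of the orbit is the sequence of signs of $\alpha_i-c$ for $i\le l$. Every word determines a unique orbit ending at $c$. A close approach to $c$ is followed by a plus and a long run of minuses. Quantitatively, consider the runs of minuses other than the one following an initial plus.

- If an orbit beginning with a plus avoids the $M^{-12}$-neighborhood of $c$, these runs have length at most $20\log M$.
- If a word of length at most $3L$ begins with a plus and these runs have length at most $20\log M$, then its orbit ending at $c$ is admissible.

The next lemma is an implicit representation in the sense of [PY].

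**Lemma 7.1.** *Let $(\alpha_i)$ be admissible and put $D=Df^l(\alpha_1)$. For $x_0\in\mathbb D$ and $|\xi-\alpha_{l+1}|<\eta^5$, there is a unique $G$-orbit with $x_{l+1}=\xi$ and $|x_i-\alpha_i|\le\eta^3$. It is holomorphic in $(x_0,\xi)$. The functions $X=x_1$ and $Y=x_l$ have the following properties.*

1. *$|x_i-\alpha_i|\le C\eta^{-1}(\delta+|\xi-\alpha_{l+1}|)$ and $|\partial x_i/\partial x_0|\le\delta^{i/2}$.*
2. *$D\,\partial_\xi X=1+O(\eta)$. The error is $O(\delta^{1/3})$ when $\xi=\alpha_{l+1}$.*
3. *Suppose two admissible orbits have the same first $k\ge M$ signs. Then their values of $X$ at the same $x_0$ differ by at most $1.8^{-k}$, provided each $\xi$ is within $\delta^{1/4}$ of its terminal point.*
4. *Suppose two admissible orbits have the same terminal point and the same last $k$ signs. Then their values of $Y$ at the same $\xi$ differ by at most $20\delta^{k/2}$.*

*Proof.* Use the contraction argument of Corollary 4.4(2). By (7.1), the linear part has an inverse of norm at most $3/\eta$. This gives existence, uniqueness and the first estimate in (1).

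A variation with $\xi$ fixed is solved backward, and consecutive terms have ratio $O(\delta/\eta)$. This gives the second estimate in (1). A variation with $x_0$ fixed is solved forward, and consecutive terms have ratio
$$f'(\alpha_i)\big(1+O(\eta^{-1}|x_i-\alpha_i|+\eta^{-2}\delta)\big).$$
Multiplying gives (2).

In (3), the two $f$-orbits are $\eta^6$-close up to time $k-C\log M$. Both $G$-orbits are therefore solutions for the same truncated orbit, and (2) and (7.1) apply. In (4), both tails are solutions for the common suffix, and (1) applies. ∎

For a word $w$, we write $X_w,Y_w$ for the functions of its orbit ending at $c$.

### 7.2 Many near tangencies at once

Let $v_0$ consist of $\lceil M\rceil$ pluses. For $1\le j\le N$, let $v_j$ be a word of length $L$ made of pluses, then the binary digits of $j$ written as signs in a block of fixed length, then one minus. Distinct $v_j$ differ within their last $C\log M$ signs. Each $v_j$ gives a parabola
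$$H_j(u)=h\big(u,Y_{v_j}(0,u)\big),\qquad|u-c|<\eta^5.$$
We look for one horizontal shift that makes all these parabolas tangent to leaves of admissible orbits.

Put $\tau=\exp(-M^{0.9})$. Let $\mathcal A$ be the set of $x\in[1-2\tau,1-\tau]$ such that $|f^i(x)-c|\ge M^{-12}$ for $0\le i<L$. We claim that
$$|\mathcal A|\ge(1-CLM^{-12})\tau.\tag{7.2}$$
Indeed, every lap of $f^i$ covers $(-1,1)$. The components of $f^{-i}[-\frac12,\frac12]$ are disjoint, have bounded Poincaré diameter, and are mapped with bounded distortion, by the Koebe principle. Those meeting $[1-2\tau,1-\tau]$ lie in $[1-C\tau,1]$. So each $i$ removes measure at most $CM^{-12}\tau$.

For $x\in\mathcal A$, let $X^x(u)=X(u,f^L(x))$ be the function given by the orbit of $x$. Define
$$\Theta_j(x)=\max_{|u-c|\le\eta^6}\big(H_j(u)-X^x(u)\big).$$
The expression in parentheses equals $f(u)-x+O(\delta/\eta)$ on the complex disk $|u-c|<\eta^5$. Its maximum is therefore unique and nondegenerate. Lemma 7.1 gives
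$$\Theta_j(x)=1-x+O(\delta/\eta),\qquad\Theta_j'(x)=-1+O(\delta^{1/3}).$$

The graphs of $X^x$ for distinct $x$ are disjoint, since a common point would determine both the word and $f^L(x)$. Hence $\Theta_j$ is injective. By (7.2), $\Theta_j(\mathcal A)$ misses a subset of $[\tau,2\tau]$ of measure at most $CLM^{-12}\tau$. Since $NLM^{-12}=o(1)$, there are $t\in[\tau,2\tau]$ and $x^j\in\mathcal A$ with
$$t=\Theta_j(x^j)\qquad\text{for all }0\le j\le N.$$

Let $w_j$ be the word of $x^j$, of length $L$. Form the admissible words
$$W_0=(\text{first }\lceil10M\rceil\text{ signs of }w_0)\,v_0,\qquad W_j=w_jv_{j+1}\ \ (1\le j<N),\qquad W_N=w_Nv_0.$$
Let $D_j$ be the derivative $D$ of $W_j$, and put $\Phi_j(u)=H_j(u)-X_{W_j}(u,c)$. This function has a critical point $u_j$ within $\delta^{1/3}$ of $c$, with $\Phi_j''(u_j)$ close to $-4$. By Lemma 7.1(3),
$$|\Phi_0(u_0)-t|\le1.8^{-10M},\qquad|\Phi_j(u_j)-t|\le1.8^{-L}\quad(j\ge1).\tag{7.3}$$

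Suppose an orbit reaches a fold point $(z,y)$, with $z$ near $c$, after a word ending in $v_j$. Suppose $h$ is replaced there by $h+\sigma$, and the orbit then follows $W_j$ to a fold point with first coordinate $z'$. Then $X_{W_j}(z,z')=h(z,y)+\sigma$, that is,
$$X_{W_j}(z,z')-X_{W_j}(z,c)=\Phi_j(z)+\sigma+O(\delta^{|v_j|/2}).\tag{7.4}$$
The error is holomorphic in $z$ and in the preceding fold coordinate. For $|z'-c|\le2\delta^{1/3}$, the left side has derivative $(1+o(1))/D_j$ in $z'$. By Cauchy's estimate, it has derivative $O(\delta^{1/3}/|D_j|)$ in $z$.

### 7.3 The next two renormalizations

The word $W_0$ ends in $v_0$, so it can be repeated. We rescale as one does near a homoclinic tangency [PT]. Put $\kappa=-\Phi_0''(u_0)/2$ and
$$z=s(Z)=u_0+\frac{2Z}{\kappa D_0}.$$
Since $\delta^{M/2}=o(D_0^{-2})$, equation (7.4) becomes
$$Z'=\lambda-2Z^2+o(1),$$
uniformly on bounded complex sets. The parameter $\lambda$ is an affine function of $\sigma=\sigma_0$. By (7.3), all values $\lambda\in[0.9,1.1]$ are attained with $|\sigma_0+t|\le2\cdot1.8^{-10M}$.

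By Rouché's theorem this defines a holomorphic renormalization $G'$ on $\mathbb D^2$. Its period is $r=|W_0|+1\le12M$, and its chart is $\psi(Z',Z)=(X_{W_0}(sZ,sZ'),\,sZ)$.

Next we use a classical property of the quadratic family (see [Mc]). The family $\lambda-2x^2$ has renormalization windows with itinerary $+-\cdots-$ accumulating at $\lambda=1$. As the period grows, the rescaled return maps converge to the quadratic family on compact subsets of $\mathbb C$, and the iterate from the critical value back to the critical point becomes affine on that scale.

Fix such a window, of a large period $r_*$, once and for all. For large $M$, formula (3.1) gives a renormalization $G''$ of $G'$ with period $r_*$ and chart $\psi'$, close to $(q(x),x)$ on $\mathbb D^2$. Normalize a horizontal slice $f''$ of its first coordinate by $f''(\pm1)=-1$. By the intermediate value theorem, choose $\lambda$, and hence $\sigma_0$, so that the critical value of $f''$ is $1$.

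Put $M''=rr_*M\le CM^2$. The Jacobian of $G''$ is a product of $rr_*$ Jacobians of $G$ and a bounded ratio of chart Jacobians. Thus, if $\big|\log|\partial_yh|+M\big|\le\epsilon M$, the same holds for $G''$ with $M''$ and $\epsilon+C/M''$. Starting from $G_0$, where $\epsilon=0$, we obtain an infinite sequence of standard maps.

### 7.4 The chain of folds

Put $\omega=5^{-3L}$, and define the open set
$$V=\{(X_{v_1}(y,\xi),y):\ 0.4<y<0.6,\ |\xi-u_1|<\omega\}.$$
It is a narrow strip near $x=\frac12$. Let $V''$ be the corresponding set for $G''$, which is already determined. We arrange for $V$ to be carried into $\psi\psi'(V'')$.

Consider the fold points $(\xi,Y_{W_N}(u_N,\xi))$ with $\xi\in s(I)$. Since $W_N$ ends in $v_0$, their images under $(h+\sigma_0,x)$ form, in the chart $\psi$, a curve $o(1)$-close to the parabola of $G'$. In the chart $\psi\psi'$, a subarc is close to $\{(f''(y),y):0.4\le y\le0.6\}$. This arc crosses the central leaf of $V''$.

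Let $\xi_*$ be a parameter of crossing. By Lemma 7.1 and (7.1), $V''$ contains a disk of radius $e^{-M^7}$ about the crossing point.

Take the reference fold coordinates $\frac12,u_1,\dots,u_N,\xi_*$, joined by the words $v_1,W_1,\dots,W_N$. For $1\le j\le N$, choose $\sigma=\sigma_j$ so that the $j$-th fold equation holds exactly along this sequence. By (7.3) and (7.4),
$$|\sigma_j+t|\le2\cdot1.8^{-L}.$$

The $N$ reference fold points have $y<0$. Their backward itineraries differ within $C\log M$ steps, and $\|DG^{-1}\|\le e^{2M}$. So they are at least $e^{-CM\log M}$ apart. Choose the following cutoff functions.

- $\chi_j$ equals $1$ on the disk of radius $e^{-M\log^2M}$ about the $j$-th fold point, and is supported in the disk of twice that radius.
- $\varphi(x)$ equals $1$ for $|x-c|\le\eta/4$, and is supported in $|x-c|<\eta/2$.
- $\chi_0(y)$ equals $1$ on $[0.6,0.8]$, and is supported in $(0.5,0.9)$.

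Define $\hat G=(\hat h,x)$ by
$$\hat h=h-t\varphi(x)+\upsilon,\qquad\upsilon=(\sigma_0+t)\varphi(x)\chi_0(y)+\sum_{j=1}^N(\sigma_j+t)\chi_j.$$
Along the words we have $\hat h=h$. At the folds of $W_0$ we have $\hat h=h+\sigma_0$, and near the $j$-th reference fold we have $\hat h=h+\sigma_j$. So $G'$ is a renormalization of $\hat G$, and the reference sequence is an orbit of $\hat G$.

Take a point of $V$, and let $\Delta_j$ be the deviation of its $j$-th fold coordinate from the reference. Then $|\Delta_0|\le1$ and $|\Delta_1|<\omega$. We have $\Phi_j'(u_j)=0$ and $|D_j|\le5^{2L}$. As long as $|\Delta_j|\le\omega$, equation (7.4) can therefore be solved for the next coordinate, and
$$|\Delta_{j+1}|\le\tfrac18|\Delta_j|+\delta^{L/4}|\Delta_{j-1}|.$$
By induction, $|\Delta_j|\le2^{1-j}\omega$ for $1\le j\le N$, and the fold points stay where $\chi_j=1$.

The last word and the two charts expand distances by at most $e^{CM^2}$. Since $2^{-N}e^{CM^2}<e^{-M^7}$, an iterate of $\hat G$ maps $V$ into $\psi\psi'(V'')$.

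Before that time the orbit avoids $\psi(Q)$. Indeed, a point of $\psi(Q)$ has just left a fold and returns near $c$ in $r$ steps, whereas $W_1,\dots,W_N$ are longer than $r$.

### 7.5 Assembling the levels

*Proof of Theorem B.* We first write the perturbation as a composition, $\hat G=P_2GP_1$.

The map $P_2(x,y)=(x-t\varphi(y)\tilde\varphi(x),y)$ produces the shift. Here $\tilde\varphi$ is a cutoff equal to $1$ on $[\frac12,\frac32]$ and supported in $(0,2)$.

The map $P_1(x,y)=(x,y+\nu)$ is defined by $h(x,y+\nu)=h(x,y)+\upsilon$. By the bounds on $\partial_yh$, the solution $\nu$ is a bounded holomorphic function of $(x,y,e^{3M}\upsilon)$ for $|e^{3M}\upsilon|<1$, and vanishes for $\upsilon=0$.

Put $P=P_1P_2$, which is the identity near $\partial Q$. The bounds on $t$ and $\sigma_j+t$ give, for every $k$,
$$\|P-\mathrm{id}\|_{C^k}\le\exp(-M^{0.8})\quad\text{if }M\ge M(k).\tag{7.5}$$
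We have $GP=P_2^{-1}\hat GP_2$. So $GP$ renormalizes to $G'$ in the chart $\hat\psi=P_2^{-1}\psi$, which is a translate of $\psi$.

Now let $G_0,G_1,\dots$ be the maps from Section 7.3, so that $G_{m+1}=G_m'$ and $G_{m+2}=G_m''$ for even $m$. Their parameters are $M_m=R_mM_0$. For even $m$, let $P^{(m)}$, $\hat\psi_m$ and $V_m$ be the objects just constructed. For odd $m$, let $P^{(m)}=\mathrm{id}$ and $\hat\psi_m=\psi'$. Define diffeomorphisms $\Pi_n$ by the infinite compositions
$$\Pi_n=P^{(n)}\circ\big(\hat\psi_n\Pi_{n+1}\hat\psi_n^{-1}\big),$$
each conjugated factor being extended by the identity.

The charts are analytic, and $\hat\psi_i^{\pm1}$ has $C^k$ norm at most $e^{C_kr_i}$. Also $\sum_{i<m}r_i\le C\sqrt{M_m}$ for even $m$. By (7.5), for large $m$ the factor coming from level $m$ is within
$$\exp\big(C_k\sqrt{M_m}-M_m^{0.8}\big)$$
of the identity in $C^k$. So the compositions converge in $C^\infty$. If $M_0$ is large, all $\Pi_n$ are uniformly $C^4$-close to the identity.

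Put $E_n=G_n\Pi_n$. The intermediate iterates of $\hat\psi_n(Q)$ avoid $\hat\psi_n(Q)$, because their second coordinates lie outside $s_n(I)$. Hence $E_n^{r_n}\hat\psi_n=\hat\psi_nE_{n+1}$.

To restore the Hénon-like form, let $S_n=(\pi_x\Pi_n,\pi_y)$, extended by the identity outside $Q$, and put
$$F_n=S_nE_nS_n^{-1},\qquad\psi_n=S_n\hat\psi_nS_{n+1}^{-1}.$$
Then $\pi_yF_n=\pi_x$, and (3.1) holds. Each $F_n$ is $C^3$-close to $(q(x),x)$, and $\|D\psi_n^{\pm1}\|\le e^{Cr_n}$. So $F=F_0$ has a priori bounds with an absolute constant $K$.

Take $b=2e^{-M_0}$, so that $0<|\operatorname{Jac}F|\le b$. We have $r_n=r_*$ for odd $n$, and $r_n\le12M_0R_n$ for even $n$. Therefore $r_n+r_{n+1}\le CR_n\log(1/b)$ for all $n$.

The deeper perturbations act only on $\hat\psi_m(Q)$. By Section 7.4, an iterate of $E_m$ thus maps $V_m$ into $\hat\psi_m\hat\psi_{m+1}(V_{m+2})$. So the orbit of $V_m$ is defined forever and enters every deeper renormalization domain. These domains are closed and nested, and their first return times tend to infinity. Hence no point of $V_m$ converges to a periodic orbit.

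It follows that $S_m(V_m)$ is a wandering domain of $F_m$ for every even $m$. The charts give wandering domains at the odd levels. ∎

**Remark 7.2.** A simpler version of this construction gives maps of unbounded type to which Theorem A applies. Omit Sections 7.2 and 7.4 except for equation (7.4), and use the word $+-\cdots-$ of length $\lceil\sqrt M\rceil$ as both $W_0$ and $v_0$. The computation in Section 7.3 is unchanged, and gives $|\sigma_0|\le C3^{-\sqrt M}$. This shift is realized by $P_2$ alone. Now $\sum_{i<m}r_i\le CM_m^{1/3}$, so the compositions in Section 7.5 again converge. The resulting map has a priori bounds and unbounded periods, with $r_n+r_{n+1}=O(\sqrt{R_n})$.
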